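\documentclass[letterpaper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BR}{\mathbb R}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\CK}{\mathcal K}
\newcommand{\CB}{\mathcal B}
\newcommand{\CG}{\mathcal G}
\newcommand{\CM}{\mathcal M}
\newcommand{\CT}{\mathcal T}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Homological representations and $L^2$-torsion]{Approximating determinants and $L^2$-torsion in homological representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

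\begin{abstract}
Let $\varphi$ be a fully irreducible atoroidal automorphism of a free group. We show that the $L^2$-torsion of its mapping torus is determined by the eigenvalues of $\varphi$ in homological representations. As a consequence, the mapping torus has a cofinal chain of finite index subgroups along which homology torsion grows at the rate predicted by L\"uck. Both results come from an approximation theorem for the Fuglede--Kadison determinants of arbitrary integral matrices over a class of hyperbolic groups. This class contains these mapping tori, as well as free groups and surface groups.
\end{abstract}
\maketitle

\section{Introduction}

Let $F=F_n$ be a free group of rank $n\geq 3$, and let $K\leq F$ have finite index. The stabilizer of $K$ in $\Aut(F)$ has finite index and acts on $H_1(K,\BZ)$. This action is the \emph{homological representation} $\rho_K$. In \cite{H1}, Hadari studies these representations, for characteristic $K$, together with their analogs for surfaces. He asks how much of the mapping class group they see. For a single automorphism of $F$ the question reads as follows.

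\begin{question}
Which invariants of $\varphi\in\Aut(F)$ can be recovered from its images in homological representations?
\end{question}

Recall that $\varphi$ is \emph{fully irreducible} if no positive power of $\varphi$ preserves the conjugacy class of a nontrivial proper free factor. It is \emph{atoroidal} if no positive power preserves a nontrivial conjugacy class of $F$. Hadari \cite{H2} proved that a fully irreducible automorphism has an eigenvalue off the unit circle in some homological representation. The corresponding theorem for surfaces is due to Hadari and to Liu \cite{Liu}. These results produce a single eigenvalue, and we are interested in the bulk of the spectrum. Given $K$, choose $r\geq1$ with $\varphi^r(K)=K$ and put
$$h(\varphi,K)=\frac{1}{r[F:K]}\sum_{\lambda}\log^+|\lambda| ,$$
where $\lambda$ runs over the eigenvalues of $\rho_K(\varphi^r)$ with multiplicity. This number does not depend on $r$.

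\begin{question}\label{q2}
How large is $h(\varphi,K)$ when $K$ is deep in $F$?
\end{question}

The answer is given by the $L^2$-torsion $\rho^{(2)}(G_\varphi)$ of the mapping torus $G_\varphi=F\rtimes_\varphi\BZ$. This invariant plays the role that hyperbolic volume plays for fibered $3$-manifolds.

\begin{theorem}\label{thm1}
If $\varphi$ is fully irreducible and atoroidal, then
$$\limsup_K\, h(\varphi,K)=-\rho^{(2)}(G_\varphi),$$
where $K$ runs over the finite index subgroups of $F$, directed by reverse inclusion.
\end{theorem}

Call a chain $G\geq G_1\geq G_2\geq\cdots$ of finite index subgroups \emph{cofinal} if every finite index subgroup of $G$ contains some $G_i$.

\begin{theorem}\label{thm2}
If $\varphi$ is fully irreducible and atoroidal, then $G_\varphi$ has a cofinal chain $(G_i)$ with
$$\lim_{i\to\infty}\frac{\log|\Tor H_1(G_i,\BZ)|}{[G_\varphi:G_i]}=-\rho^{(2)}(G_\varphi).$$
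\end{theorem}

The method is not tied to the matrix that computes $\rho^{(2)}(G_\varphi)$, nor to the group $G_\varphi$. We say that a group is \emph{admissible} if it is nonelementary hyperbolic, virtually compact special, and has the following property:
\begin{quote}
every finitely generated subgroup of a quasiconvex subgroup of infinite index is quasiconvex.
\end{quote}
Nonabelian free groups of finite rank and the fundamental groups of closed hyperbolic surfaces and $3$-manifolds are admissible. So are the groups $G_\varphi$ above (Lemma \ref{adm}).

For a matrix $D$ over $\BZ G$ and a finite index subgroup $G'$, let $D[G']$ be the matrix of $D$ in the permutation representation on $G/G'$. Write $\det'$ for the product of the nonzero singular values. Write $\det'_G$ for its analog in the regular representation, the Fuglede--Kadison determinant in the sense of \cite[Chapter 3]{Lu}.

\begin{theorem}\label{thm3}
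Every admissible group $G$ has a cofinal chain $(G_i)$ such that, for every matrix $D$ over $\BZ G$,
$$\lim_{i\to\infty}\frac{\log\det' D[G_i]}{[G:G_i]}=\log{\det}'_G D .$$
\end{theorem}

\subsection{The approximation conjectures}
L\"uck conjectured the limit formula of Theorem \ref{thm3} for every chain of finite index normal subgroups with trivial intersection; see \cite[Question 13.52]{Lu} and \cite{Lu2}. It holds for $\BZ$ \cite[Lemma 13.53]{Lu}. For free abelian groups, Mahler measures are approximated along suitable sequences of subgroups \cite{Le1}. Kammeyer \cite{Kam} recently showed that the conjecture fails in general, so one should ask whether good chains exist. We know of no earlier construction of such a chain, even for a nonabelian free group. The upper bound is known in general \cite{Le2}, and the whole difficulty is to control very small singular values.

Theorem \ref{thm2} belongs to a family of conjectures of L\"uck, Bergeron--Venkatesh \cite{BV} and L\^e \cite{Le2} on the growth of torsion. It is the analog for $G_\varphi$ of the form in which L\^e allows arbitrary finite index subgroups \cite[Conjecture 1(b)]{Le2}. For free-by-cyclic groups the predicted equality was known for polynomially growing automorphisms, where both sides vanish \cite{Clay,AHK}. Guo's examples \cite{Guo} show that, already for hyperbolic $3$-manifolds, it cannot hold along every cofinal chain.

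Our results have three limitations. The subgroups we construct need not be normal, so the conjectures remain open for normal chains, and Question \ref{q2} remains open for characteristic $K$. We treat only fully irreducible atoroidal automorphisms. Finally, we do not address whether $\rho^{(2)}(G_\varphi)\neq0$; for this see \cite{Clay}.

\subsection{Sketch of proof of Theorem \ref{thm3}}
A theorem of Kielak reduces us to matrices $1-A$, where some homomorphism $\theta\colon G\to\BZ$ is positive on the support of $A$. Twisting such a matrix by $e^{-s\theta}$ with $s$ large makes it invertible in every unitary representation. We then proceed as follows.
\begin{enumerate}
\item In Section \ref{cut} we pass to a finite cover and change $\theta$ by a very sparse cocycle, so that its level sets carry quasiconvex subgroups. We cut along a sparse family of these level sets.
\item In Section \ref{glue} we reglue many copies of the resulting pieces. Some regluing has determinant at least a certain \emph{capacity}, up to an error proportional to the size of the cut. The capacity is an infimum over changes of basis along the cut.
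\item In Section \ref{conj} we show that these changes of basis cannot push the capacity much below the Fuglede--Kadison determinant. The reason is that consecutive level sets carry subgroups which stay almost disjoint in suitable finite quotients.
\end{enumerate}
Step (2) rests on the work of Kempf--Ness \cite{KN}, Zhang \cite{Zh} and Franks--Walter \cite{FW}. Averaging a partition function over all covers of a graph is an idea familiar from Vontobel's work \cite{Von}. The use of almost orthogonal subalgebras in step (3) goes back to Popa \cite{Po}.

\section{Determinants and special groups}

\subsection{Determinants}
Let $\CM$ be a von Neumann algebra with a finite trace $\tau$. For $d\times d$ matrices over a group von Neumann algebra we normalize by $\tau(1)=d$. Put $\log\det S=\tau(\log|S|)\in[-\infty,\infty)$, and write $\det_G$ to specify the group. The \emph{Brown measure} $\mu_S$ is a measure of mass $\tau(1)$ on the spectrum of $S$ which satisfies $\log\det(1-zS)=\int\log|1-z\lambda|\,d\mu_S(\lambda)$. We need the following facts from \cite{Bro}.
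\begin{enumerate}
\item[(B1)] If $h$ is holomorphic near the spectrum of $S$, then $\mu_{h(S)}=h_*\mu_S$ and $\tau(h(S))=\int h\,d\mu_S$.
\item[(B2)] $\int\log^+|\lambda|\,d\mu_S\leq\tau(\log^+|S|)$ and $\int|\lambda|^2d\mu_S\leq\tau(S^*S)=\|S\|_2^2$.
\item[(B3)] The Brown measure of a block triangular operator is the sum of the Brown measures of its diagonal blocks.
\item[(B4)] $\log\det$ is subharmonic along holomorphic families.
\end{enumerate}

\subsection{Matrices on covers}
Let $G$ be admissible, and fix finitely many matrices over $\BC G$. Choose a finite $2$-dimensional $\Delta$-complex $X$ with one vertex and fundamental group $G$, in which every nontrivial element of their supports is an oriented edge. Let $D$ be one of the matrices, with coefficient $D_e$ at the edge $e$ and coefficient $D_1$ at the identity. Given a cover $Y\to X$ and a local system $V$ on $Y$, define an operator $D(Y,V)$ on vector valued functions on the vertices of $Y$ by
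$$(D(Y,V)\xi)(v)=D_1\xi(v)+\sum_{e\colon v\to v'}\bigl(D_e\otimes V(e)\bigr)\xi(v').$$
An integral cocycle $\chi$ on $Y$ and a number $y\in\BC^*$ give a rank one local system $y^\chi$. We put $\|\chi\|=\sum_e|\chi(e)|$. The degree of $Y$ over $X$ is denoted $\deg Y$.

Fix a homomorphism $\theta\colon G\to\BZ$, regarded as a cocycle on $X$ and on its covers. For square $D$ and finite $Y$ put
$$m(D,Y)=\int_{|x|=1}\log|\det D(Y,x^\theta)|\,dx ,$$
where $dx$ is the Haar probability measure.

\begin{lemma}\label{upper}
Suppose that $\det_GD>0$, and let $\epsilon>0$. There is a finite cover $X_0$ of $X$ such that $m(D,Y)\leq(\log\det_GD+\epsilon)\deg Y$ for every finite cover $Y$ of $X_0$.
\end{lemma}

\begin{proof}
The norm of $D$ in all unitary representations is bounded by some $b$. Choose a polynomial $p$ with $p(t)\geq\frac12\log t$ on $(0,b^2]$ and $\tau(p(D^*D))\leq\log\det_GD+\epsilon$. Choose a regular cover $X_0$ whose group contains no nontrivial element of the support of $p(D^*D)$. For every $Y$ over $X_0$ and every $|x|=1$, the trace of $p(D^*D)(Y,x^\theta)$ is then $\deg Y\cdot\tau(p(D^*D))$.
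\end{proof}

For $Y$ finite and connected, let $L_Y(D,y^\chi)$ denote the logarithm of the Fuglede--Kadison determinant, over $\pi_1Y$, of the operator $D(\wt X,y^\chi)$ on the universal cover. Thus $L_Y(D,1)=\deg Y\cdot\log\det_GD$.

\begin{lemma}\label{lip}
If $D$ is $n\times n$ and $\det_GD>0$, then $|L_Y(D,e^{s\chi})-L_Y(D,1)|\leq n\|\chi\|\,|s|$ for all $s\in\BR$.
\end{lemma}

\begin{proof}
The function $y\mapsto L_Y(D,y^\chi)$ is subharmonic by (B4). It is radial, because twisting by a unitary character preserves the trace. It is therefore a convex function of $s=\log|y|$. Divide the rows at each vertex $v$ of $Y$ by $\exp(|s|\sum_{e\colon v\to v'}|\chi(e)|)$. The resulting operators are uniformly bounded, so the function is at most $n\|\chi\||s|+O(1)$. A convex function with this bound which is finite at $0$ is $n\|\chi\|$-Lipschitz.
\end{proof}

Suppose that $\theta$ is strictly positive on the support of a square matrix $A$. Then $\log\det_G(1-A)\geq0$, since the twist by $x^\theta$ gives a radial subharmonic function on $\BC$ which vanishes at $0$. Sections \ref{cut}--\ref{main} prove the following.

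\begin{prop}\label{key}
Let $G$ be admissible, let $A$ be an $n\times n$ matrix over $\BC G$, and suppose that $\theta$ is strictly positive on the support of $A$. For every finite cover $X_0$ of $X$ and every $\epsilon>0$ there is a connected finite cover $Y$ of $X_0$ with
$$m(1-A,Y)\geq(\log{\det}_G(1-A)-\epsilon)\deg Y .$$
\end{prop}

\subsection{Quasiconvex subgroups}
Let $\Gamma$ be a torsion free, nonelementary, virtually compact special hyperbolic group. We use the following results.
\begin{enumerate}
\item[(S1)] Quasiconvex subgroups of $\Gamma$ are separable, and are retracts of finite index subgroups \cite{HW1}.
\item[(S2)] If $H$ is quasiconvex of infinite index, there is $g\neq1$ such that $\langle H,g\rangle\cong H*\langle g\rangle$ is quasiconvex \cite{Arz}.
\item[(S3)] Suppose that $\Gamma$ acts cocompactly on a tree with quasiconvex edge stabilizers. Then the vertex stabilizers are quasiconvex \cite[Proposition 1.2]{Bow}. Moreover, there is $k_0$ such that no nontrivial element fixes $k_0$ distinct edges, because quasiconvex subgroups have finite height \cite{GMRS}.
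\item[(S4)] Let $H,H'$ be quasiconvex, with $H\cap gH'g^{-1}=1$ for all $g\in\Gamma$. There are a finite index normal subgroup $\Gamma'$ and a homomorphism $\Gamma'\to H$ which is the identity on $\Gamma'\cap H$ and is trivial on $\Gamma'\cap gH'g^{-1}$ for all $g$. This is the trivial wall projection theorem of Haglund--Wise \cite[Section 5]{HW2}, combined with their canonical retraction; see also \cite{She}.
\end{enumerate}

\section{Cutting along quasiconvex tracks}\label{cut}

Let $\psi$ be an integral cocycle on a connected finite cover $X_1$ of $X$. Choose a function $f\colon\wt X\to\BR$ which is integral on vertices, affine on simplices, and has coboundary $\psi$. The \emph{tracks} of $\psi$ at level $a\in\frac12+\BZ$ are the components of $f^{-1}(a)$. Each track separates $\wt X$ into two parts. The tracks are therefore the edges of a dual tree, on which $\pi_1X_1$ acts cocompactly. The stabilizer of a track acts cocompactly on it, so it is finitely generated.

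\begin{lemma}\label{sparse}
Given a finite cover $X_0$ of $X$ and $\eta>0$, there are a connected finite cover $X_1$ of $X_0$ with torsion free fundamental group and an integral cocycle $\chi$ on $X_1$ with the following properties. We have $\|\chi\|\leq\eta\deg X_1$, and the tracks of $\psi=\theta-\chi$ have quasiconvex stabilizers.
\end{lemma}

\begin{proof}
We may assume that $G_0=\pi_1X_0$ is the fundamental group of a compact special cube complex. An essential hyperplane gives a minimal action of $G_0$ on a tree $\CT$ with one orbit of edges and quasiconvex edge stabilizers. Fix an edge $\mathfrak e$ of $\CT$ with stabilizer $H$. Fix also an equivariant map from the vertices of $\wt X$ to those of $\CT$. The simplices with vertices on both sides of $\mathfrak e$ form finitely many $H$-orbits. They therefore lie in a connected $H$-cocompact subcomplex $\wt N$.

By (S1) and (S2), there is a finite cover $X'$ of $X_0$ in which $N=\wt N/H$ embeds, and whose fundamental group retracts onto a subgroup $H*\langle g\rangle$. Realize the retraction by a cellular map $X'\to B\vee S^1$, where $B$ is a classifying complex for $H$. The $j$-fold cyclic cover of $B\vee S^1$ is a circle with $j$ copies of $B$ attached. Let $X_1$ be its pullback to $X'$. The complex $N$ lifts to $X_1$, and its fundamental group maps onto that of one copy of $B$.

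Place on this copy a fixed cocycle representing $\theta|_H$, extend it by zero, and pull it back to $X_1$. The norm of the resulting cocycle is bounded independently of $j$. Indeed, the $j$ lifts of an edge of $X'$ together traverse the chosen copy exactly as the edge itself traverses $B$. On $N$ the cocycle differs from $\theta$ by the coboundary of a function which is bounded independently of $j$. Extend this function by zero and subtract its coboundary. We obtain a cocycle $\chi$ which agrees with $\theta$ on every edge of $N$, and whose norm is still bounded independently of $j$. For $j$ large, $\|\chi\|\leq\eta\deg X_1$.

The cocycle $\psi$ vanishes on $N$, so its tracks avoid all $\pi_1X_1$-translates of $\wt N$. Collapse the edges of $\CT$ outside the $\pi_1X_1$-orbit of $\mathfrak e$. The vertices of the simplices which meet a given track all map to a single vertex of the collapsed tree, and the stabilizer of the track fixes that vertex. Vertex stabilizers of the collapsed tree are quasiconvex by (S3), and have infinite index by minimality. Admissibility now shows that the stabilizer of the track is quasiconvex.
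\end{proof}

\begin{lemma}\label{quot}
Let $X_1$ and $\psi$ be as in Lemma \ref{sparse}, and suppose that $\psi$ is not a coboundary. Let $k\in\psi(\pi_1X_1)$ be sufficiently large, let $a\in\frac12+\BZ$, and let $\Gamma\leq\pi_1X_1$ be the preimage of $2k\BZ$. There are subgroups $H^0,H^1\leq\Gamma$, finite quotients $Q_i$ of $\Gamma$, and a constant $C$ such that:
\begin{enumerate}
\item the stabilizer of a track at level $a+jk$ is conjugate in $\Gamma$ into $H^0$ if $j$ is even, and into $H^1$ if $j$ is odd;
\item every nontrivial element of $\Gamma$ has nontrivial image in $Q_i$ for $i$ large;
\item the images $H_i^0,H_i^1$ in $Q_i$ satisfy $|H^0_i\cap qH^1_iq^{-1}|\leq C$ for all $q\in Q_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $f$ is proper on the connected infinite cyclic cover $\wt X/\ker\psi$. By periodicity there is an integer $k_1$ such that, in this cover, every level set $f^{-1}(b)$ lies in one component of the slab $f^{-1}(b-k_1,b+k_1)$. Take $k>2k_1+k_0$, where $k_0$ is given by (S3) for the tree dual to all tracks.

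For $j=0,1$, lift to $\wt X$ the slab component containing the level $a+jk$, and let $H^j$ be the stabilizer of the lift. Then (1) holds. The groups $H^j$ are vertex stabilizers in the tree dual to the tracks at levels $a\pm k_1+k\BZ$, so they are quasiconvex. An element of $H^0\cap gH^1g^{-1}$ with $g\in\Gamma$ preserves every track which separates the two corresponding slab components. There are at least $k-2k_1$ such tracks, so the element is trivial.

Let $r\colon\Gamma'\to H^0$ be given by (S4). Let $M_i$ be a decreasing sequence of finite index normal subgroups of $\Gamma$ with trivial intersection. Let $L_i$ be the normal core in $\Gamma$ of $r^{-1}(H^0\cap M_i)$, and put $Q_i=\Gamma/(L_i\cap M_i)$. Then (2) holds. Each $L_i$ contains all the groups $\Gamma'\cap gH^1g^{-1}$. Suppose that $h\in H^0$ has the same image in $Q_i$ as an element of one of these groups. Then $h\in L_i$, so $h=r(h)\in M_i$, and $h$ is trivial in $Q_i$. This proves (3) with $C=[\Gamma:\Gamma']$.
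\end{proof}

\section{Regluing}\label{glue}

This section is finite dimensional linear algebra. Let $\CK=\bigoplus_\Sigma\CK_\Sigma$ be an orthogonal decomposition of a nonzero finite dimensional Hilbert space, and let $\alpha,\beta$ be operators on $\CK$. Define
$$\capa(\alpha,\beta)=\inf_g\frac{\det(\alpha^*g^*g\alpha+\beta^*g^*g\beta)^{1/2}}{|\det g|},$$
where $g$ runs over $\prod_\Sigma\mathrm{GL}(\CK_\Sigma)$. A family of $\kappa\times\kappa$ matrices $u_\Sigma$ defines an operator $u=\bigoplus_\Sigma1\otimes u_\Sigma$ on $\CK\otimes\BC^\kappa$. We let $\alpha$ and $\beta$ act on this space through the first factor.

\begin{lemma}\label{cap}
\begin{enumerate}
\item For some $\kappa\geq1$ there are signed permutation matrices $u_\Sigma$ of size $\kappa$ with
$$|\det(\alpha-u\beta)|\geq\bigl(2^{-\dim\CK}\capa(\alpha,\beta)\bigr)^\kappa .$$
\item Suppose that a finite group acts unitarily on $\CK$, permuting the summands and commuting with $\alpha$ and $\beta$. Then the infimum may be taken over positive $g$ which commute with the group.
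\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that the capacity is positive. Write $\Lambda\CK$ for the full exterior algebra. For invertible $\alpha$ define
$$\Psi(\alpha,\beta)=\det\alpha\cdot\Lambda(-\beta\alpha^{-1})\in\mathrm{End}(\Lambda\CK).$$
Up to sign, the entries of $\Psi$ are the maximal minors of the column $\binom\alpha\beta$. So $\Psi$ extends polynomially to all pairs, and its image, the cone over a Grassmannian, is closed. We have
\begin{gather*}
\tr(\Lambda x\cdot\Psi)=\det(\alpha-x\beta),\qquad \|\Psi\|_2^2=\det(\alpha^*\alpha+\beta^*\beta),\\
\Lambda g\cdot\Psi(\alpha,\beta)\cdot\Lambda g^{-1}=\Psi(g\alpha,g\beta)/\det g .
\end{gather*}
Thus the capacity is the infimum of the norm on the conjugation orbit of $\Psi$. The logarithm of this norm is a geodesically convex function of $g^*g$ \cite{KN}. Replacing $g^*g$ by the barycenter of its orbit under the finite group proves (2).

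For (1), note that the number $\det(\alpha-u\beta)=\tr(\Lambda u\cdot\Psi^{\otimes\kappa})$ is constant on the closure of the conjugation orbit, because $u$ commutes with every $g$. Replace $\Psi$ by a point of minimal norm in this closure, and rescale. We may then assume that $\capa(\alpha,\beta)=1$ and $\alpha^*\alpha+\beta^*\beta=1$. Differentiating the norm at $g=1$ shows that $1-\alpha\alpha^*$ and $\beta\beta^*$ have the same diagonal block on each $\CK_\Sigma$.

For every operator $x$ on $\CK$,
\begin{align*}
\tr(\Psi^*\Psi\cdot\Lambda x)&=\det\bigl(1+(1-\alpha\alpha^*)(x-1)\bigr),\\
\tr(\Psi\Psi^*\cdot\Lambda x)&=\det\bigl(1+\beta\beta^*(x-1)\bigr).
\end{align*}
For invertible $\alpha$ these identities follow from $\tr\Lambda y=\det(1+y)$, and in general they follow by continuity. The right hand sides agree when $x=x_\Sigma\oplus1$.

Write $\Lambda\CK=\bigotimes_\Sigma\Lambda\CK_\Sigma$. The partial traces of $\Psi^*\Psi$ and $\Psi\Psi^*$ on $\Lambda\CK_\Sigma$ preserve degree. The operators $\Lambda x_\Sigma$ span all degree preserving operators, since the exterior powers are inequivalent irreducible representations. So the two partial traces are equal. Let the compact group $\mathbf U=\prod_\Sigma\mathrm U(\Lambda\CK_\Sigma)$ act on $\mathrm{End}(\Lambda\CK)$ by conjugation. We have shown that $\langle\xi\Psi,\Psi\rangle=0$ for every $\xi$ in its Lie algebra.

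Let $\Pi$ be the orthogonal projection onto $\mathbf U$-invariant tensors. We claim that there is a constant $b$ such that
\begin{equation}\label{laplace}
\|\Pi\Psi^{\otimes\kappa}\|_2^2=\int_{\mathbf U}\langle\gamma\Psi,\Psi\rangle^\kappa\,d\gamma\geq\kappa^{-b}
\end{equation}
for infinitely many $\kappa$ (compare \cite{Zh,FW}). The stabilizer of the line $\BC\Psi$ acts on it by a character with zero derivative, and hence of finite order. If $\kappa$ is a multiple of this order, the integrand descends to the orbit of the line. It has modulus less than $1$ except at the base point. Near that point
$$\log\langle e^\xi\Psi,\Psi\rangle=-\tfrac12\|\xi\Psi\|_2^2+O(\|\xi\|^3),$$
and the quadratic term is nondegenerate on the orbit. Laplace's method gives \eqref{laplace}.

By Schur--Weyl duality, $\Pi\Psi^{\otimes\kappa}$ is a linear combination of operators which permute the tensor factors of each $(\Lambda\CK_\Sigma)^{\otimes\kappa}$. Each of these equals $\Lambda u$, for a family of permutation matrices $u_\Sigma$, times a sign which depends only on the parities of the degrees in the factors. The diagonal sign matrices act as the parity operators of the factors. Hence $\Pi\Psi^{\otimes\kappa}$ lies in the span $\mathcal S$ of the operators $\Lambda u$, where the $u_\Sigma$ are signed permutation matrices. The orthogonal projection of $\Psi^{\otimes\kappa}$ to $\mathcal S$ therefore has squared norm at least $\kappa^{-b}$.

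Finally, suppose that a finite group acts unitarily on $\mathcal F=\bigoplus_jE_j\otimes M_j$, where the $E_j$ are its inequivalent irreducible representations. For an operator $S$ on $\mathcal F$, let $S_j\in\mathrm{End}(E_j)$ be the partial trace of its $j$-th diagonal block. By Schur orthogonality, the average of $|\tr(uS)|^2$ over the group is $\sum_j\|S_j\|_2^2/\dim E_j$. The projection of $S$ to the span of the group has squared norm $\sum_j\|S_j\|_2^2/\dim M_j$. The first sum is at least the second divided by $\dim\mathcal F$. In our case $\dim\mathcal F=2^{\kappa\dim\CK}$, so some $u$ satisfies
$$|\det(\alpha-u\beta)|^2\geq\kappa^{-b}2^{-\kappa\dim\CK}.$$
For $\kappa$ large this gives (1).
\end{proof}

\section{Changes of basis along the cut}\label{conj}

For a finite matrix $S$ put $\ell(S)=\tr\log^+|S|=\log\|\Lambda S\|$. Then $\ell(SS')\leq\ell(S)+\ell(S')$, and $\ell$ does not increase under compression. If $S$ is block triangular with diagonal blocks $S_j$, then $\ell(S)\geq\sum_j\ell(S_j)$, because the operators $\bigotimes_j\Lambda^{a_j}S_j$ are diagonal blocks of $\Lambda S$.

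Let $\Gamma$, $H^j$ and $Q_i$ be as in Lemma \ref{quot}. Fix $d=d_0+d_1$, and let $\sigma$ be the diagonal matrix with $d_0$ entries $1$ followed by $d_1$ entries $-1$. Put
$$\CB_i=M_{d_0}(\BC H^0_i)\oplus M_{d_1}(\BC H^1_i)\subset M_d(\BC Q_i).$$
These algebras act on $(\BC Q_i)^d$.

\begin{lemma}\label{mix}
Let $R\in M_d(\ell^1\Gamma)$, with image $R_i$ in $M_d(\BC Q_i)$. Suppose that
$$\sigma(1+2R)\sigma=(1+2R)^{-1},$$
and that $\|R+p\|\leq\frac17$ in the regular representation for some projection $p\in M_d(\BC)$ of rank $d_-$. Then for all $z\geq1$ and all positive invertible $g_i\in\CB_i$,
$$\liminf_{i\to\infty}\frac{\ell(zg_iR_ig_i^{-1})}{|Q_i|}\geq\int\log^+|z\lambda|\,d\mu_R(\lambda)-d_-\log\frac{8z}7 .$$
\end{lemma}

\begin{proof}
We may assume that the lower limit is finite. Call it $L$, and take all limits along a nonprincipal ultrafilter which realizes it. Let $\CM$ be the tracial ultraproduct of the algebras $M_d(\BC Q_i)$, with traces $\tr/|Q_i|$. Let $\CB\subset\CM$ be the ultraproduct of the $\CB_i$. By Lemma \ref{quot}(2), $\CM$ contains the $d\times d$ matrices over the von Neumann algebra of $\Gamma$, and the sequence $(R_i)$ represents $R$. Put $S=zR$ and $S_i=zR_i$.

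\medskip\noindent\underline{Step 1: a filtration.}
Let $Z_i=\log g_i$. Let $Z_i(t)$, for $0<t<d$, be its eigenvalues arranged increasingly, each occupying an interval of length $1/|Q_i|$. Call $t$ and $t'$ equivalent if $\lim|Z_i(t)-Z_i(t')|<\infty$. The equivalence classes are intervals.

Fix $\delta>0$. Choose points $0=t_0<\dots<t_r=d$, none interior to a class, so that each interval $(t_{j-1},t_j)$ either is the interior of a class or has length at most $\delta$. Call $j$ \emph{heavy} in the first case, and \emph{light} otherwise.

Let $E(t),E'(t)\in\CB$ be represented by the spectral projections of $Z_i$ for $(-\infty,Z_i(t)]$ and $[Z_i(t),\infty)$. Their traces are at least $t$ and $d-t$. If $t<t_j<t'$, then $Z_i(t')-Z_i(t)\to\infty$, so $E(t)$ and $E'(t')$ are orthogonal. It follows that $E_j=\sup_{t<t_j}E(t)$ has trace $t_j$, and that $1-E_j=\sup_{t'>t_j}E'(t')$. Put $E_0=0$ and $P_j=E_j-E_{j-1}\in\CB$.

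For $t<t_j<t'$, the singular values of the matrix representing $E'(t')SE(t)$ are at most $e^{Z_i(t)-Z_i(t')}$ times those of $g_iS_ig_i^{-1}$. Since $L<\infty$, the latter are bounded outside an arbitrarily small proportion. Hence $E'(t')SE(t)=0$, and so $(1-E_j)SE_j=0$. Thus $R$ is block triangular with respect to the $P_j$. Let $\mu_j$ be the Brown measure of the block $P_jRP_j$. By (B3), $\mu_R=\sum_j\mu_j$.

\medskip\noindent\underline{Step 2: the heavy blocks.}
We claim that
\begin{equation}\label{heavy}
L\geq\sum_{j\text{ heavy}}\int\log^+|z\lambda|\,d\mu_j .
\end{equation}
Fix a small $\epsilon>0$. For heavy $j$, let $W_{ij}$ be the spectral projection of $Z_i$ for the window $[Z_i(t_{j-1}+\epsilon),Z_i(t_j-\epsilon)]$. The widths of these windows are bounded by some $w$, and the distances between them tend to infinity. The projection $W_j\in\CM$ which they represent satisfies $W_j\leq P_j$ and $\tau(P_j-W_j)\leq2\epsilon$.

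Fix $q\geq1$, and compress $g_iS_i^qg_i^{-1}$ to $\sum_jW_{ij}$. The blocks which map a higher window to a lower one tend to $0$ in norm, because the $S_i$ are uniformly bounded. Removing them makes the compression block triangular, and changes $\ell/|Q_i|$ by $o(1)$. On a diagonal block, undoing the conjugation by $g_i$ changes each singular value by a factor of at most $e^w$. Therefore
$$qL\geq\lim\frac{\ell(g_iS_i^qg_i^{-1})}{|Q_i|}\geq\sum_{j\text{ heavy}}\tau\bigl(\log^+|W_jS^qW_j|\bigr)-wd .$$
The operator $W_jS^qW_j$ differs from $P_jS^qP_j=(P_jSP_j)^q$ by an operator of rank at most $4\epsilon$. By (B1) and (B2), the $j$-th term is at least
$$q\int\log^+|z\lambda|\,d\mu_j-4\epsilon q\log^+\|S\| .$$
Divide by $q$, let $q\to\infty$, and then let $\epsilon\to0$. This proves \eqref{heavy}.

\medskip\noindent\underline{Step 3: the light blocks.}
The spectrum of $R$ lies in the union of the closed discs of radius $\frac17$ about $0$ and $-1$. The Riesz idempotent for the second disc has trace $d_-$, as one sees by deforming $R$ linearly to $-p$. By (B1), this disc has $\mu_R$-measure $d_-$.

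Define $h(\lambda)=\lambda/(1+\lambda)$ for $\operatorname{Re}\lambda>-\frac12$, and $h(\lambda)=0$ for $\operatorname{Re}\lambda<-\frac12$. Put $T=h(R)$. The substitution which inverts $1+2\lambda$ preserves both half planes and changes the sign of $h$. So $\sigma T\sigma=-T$.

The complement of the two discs is connected. By Runge's theorem, $T$ and the resolvents of $R$ at points of this complement are norm limits of polynomials in $R$. They are therefore block triangular. It follows that the spectrum of $P_jRP_j$ lies in the two discs, and that $P_jTP_j=h(P_jRP_j)$.

On the first disc $\log^+|z\lambda|\leq2z^2|h(\lambda)|^2$, and on the second $\log^+|z\lambda|\leq\log(8z/7)$. By (B1) and (B2),
\begin{equation}\label{light}
\sum_{j\text{ light}}\int\log^+|z\lambda|\,d\mu_j\leq d_-\log\frac{8z}7+2z^2\sum_{j\text{ light}}\|P_jTP_j\|_2^2 .
\end{equation}

It remains to show that the last sum tends to $0$ with $\delta$. The map $T\mapsto\sum_{j\text{ light}}P_jTP_j$ is a contraction for $\|\cdot\|_2$. Since $\sigma T\sigma=-T$, it suffices to treat a matrix $T$ with a single nonzero entry $\gamma\in\Gamma$, in a position $(a,b)$ where $\sigma$ has opposite signs at $a$ and $b$.

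Let $P\in\CB_i$ be a projection. Its diagonal entries $P_{aa}$ and $P_{bb}$ are positive elements, one in $\BC H_i^0$ and the other in $\BC H_i^1$. Every coefficient of a positive element of a group algebra is bounded in modulus by the coefficient of the identity. By Lemma \ref{quot}(3),
$$\|PTP\|_2^2=\tau(P_{aa}\,\gamma P_{bb}\gamma^{-1})\leq C\,\tau(P)^2 .$$
The same inequality then holds for projections in $\CB$. Summing over light $j$ gives the bound $Cd\delta$. The lemma follows from \eqref{heavy} and \eqref{light} on letting $\delta\to0$.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{main}

Put $D=1-A$; we may assume that $A\neq0$. Call an edge of a cover \emph{active} if it lies over an edge $e$ with $A_e\neq0$. Choose $s\geq1$ such that the matrices $B_e=e^{-s\theta(e)}A_e$ satisfy $\sum_e\|B_e\|\leq\frac18$. Let $B$ be the matrix over $\BC G$ with these coefficients. Fix $0<\eta<1$.

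\subsection{The cut}
Take $X_1$, $\chi$ and $\psi=\theta-\chi$ from Lemma \ref{sparse}. The lifts to $X_1$ of an active edge of $X$ form a cycle on which $\psi$ is at least $\deg X_1-\|\chi\|>0$. So $\psi$ is not a coboundary, and Lemma \ref{quot} applies. Take $k$ as in that lemma, larger than every $|\psi(e)|$. Let $Y$ be the cover with fundamental group $\Gamma$, and put $\nu=\deg Y$.

The \emph{cut} is the image in $Y$ of the tracks at levels $a+k\BZ$. Let $c$ be the coboundary of $\lfloor(f-a)/k\rfloor$. It is a cocycle on $Y$ with values in $\{0,\pm1\}$ which records signed crossings of the cut, and $\psi$ is cohomologous to $kc$ on $Y$.

Let $d$ be $n$ times the number of active edges of $Y$ with $c\neq0$. Let $d_-$ be $n$ times the number with $c=-1$. As $a$ runs over its $k$ residues, an edge $e$ crosses the cut $|\psi(e)|$ times in total. On an active edge we have $\theta>0$, so the negative part of $\psi(e)$ is at most $|\chi(e)|$. Choose $a$ so that both $d$ and $d_-$ are at most twice their averages. For $k$ large we obtain
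\begin{equation}\label{sizes}
0<d\leq\eta\nu,\qquad kd_-\leq2n\eta\nu .
\end{equation}

Put $z=e^{sk}$. Since $e^{-s\chi(e)}A_e=e^{s\psi(e)}B_e$, twisting $D$ by $e^{-s\chi}$ gives the same operator as twisting $1-B$ by $z^c$, up to conjugation by a function on the vertices of $Y$.

\subsection{The operator on the cut}
Work on any regular cover of $Y$, finite or universal. Let $\CK$ be the space of square summable $\BC^n$-valued functions on the active edges with $c\neq0$. Let $p_\pm$ be the projections to the edges with $c=\pm1$, and put $J=p_+-p_-$. Let $\sigma$ be multiplication by $(-1)^j$ on the edges which cross a level $a+jk$. With $b_e=\|B_e\|$, define maps to and from $\CK$ by
$$(I\xi)(e)=b_e^{1/2}\xi(v')\quad\text{for }e\colon v\to v',\qquad (Ox)(v)=\sum_{e\colon v\to v'}b_e^{-1/2}B_ex(e).$$
Then $OI$ is the part of $B$ which crosses the cut, and $\|I\|^2,\|O\|^2,\|B\|\leq\frac18$. Put
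$$\CG=I(1-B)^{-1}O,\qquad R=J\CG-p_- .$$
Thus $\|R+p_-\|\leq\frac17$, and $R$ is given by a matrix in $M_d(\ell^1\Gamma)$.

We check the remaining hypothesis of Lemma \ref{mix}. Let $\pi$ be multiplication by $(-1)^{\lfloor(f-a)/k\rfloor}$ on vertices. Then $I\pi=\sigma JI$, $\pi O=-O\sigma J$ and $\pi B\pi=B-2OI$. Hence
$$\sigma J\CG J\sigma=-I(1-B+2OI)^{-1}O=-\CG(1+2\CG)^{-1}.$$
Since $1+2R=J(1+2\CG)$, this gives $\sigma(1+2R)\sigma=(1+2R)^{-1}$.

Now let $v$ be an invertible operator on $\CK$ commuting with $p_\pm$, and put $U=vp_++v^{-1}p_-$. Twisting the crossings by $U$ replaces $1-B$ by $1-B-O(U-1)I$. The determinant of this operator is $\det(1-B)\det(1-(U-1)\CG)$. Moreover,
\begin{equation}\label{ident}
(p_++vp_-)\bigl(1-(U-1)\CG\bigr)=1+R-vR .
\end{equation}
On the universal cover, $\log\det(1-B)=0$. Indeed, $\|B\|<1$, and all positive powers of $B$ have trace zero because $\theta$ is positive on the support of $B$. Taking $v=z$ in \eqref{ident}, and using $|1+\lambda-z\lambda|\leq2\max(1,z|\lambda|)$, we get
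\begin{equation}\label{ltwo}
L_Y(D,e^{-s\chi})\leq\int\log^+|z\lambda|\,d\mu_R+d\log2-d_-\log z .
\end{equation}

\subsection{A large determinant}
Let $Y_i\to Y$ be the regular cover with group $Q_i$. Decompose $\CK=\bigoplus_\Sigma\CK_\Sigma$ according to the components $\Sigma$ of the cut in $Y_i$. Unitary matrices $u_\Sigma$ of size $\kappa$ define a local system $V_u$ on $Y_i$. It is trivial away from the cut, and an edge crossing $\Sigma$ has holonomy $u_\Sigma^{\pm1}$, according to the sign of $c$. By \eqref{ident} with $v=zu$,
\begin{equation}\label{finite}
|\det D(Y_i,V_u\otimes e^{-s\chi})|=|\det(1-B)|^\kappa\,z^{-\kappa d_-|Q_i|}\,|\det(1+R_i-zuR_i)| ,
\end{equation}
where $\det(1-B)$ is computed on $Y_i$. The power series for the logarithm and Lemma \ref{quot}(2) give $\log|\det(1-B)|=o(|Q_i|)$.

We apply Lemma \ref{cap} to $\alpha=1+R_i$ and $\beta=zR_i$, with the group $Q_i$. For each component of the cut in $Y$, choose a track above it whose stabilizer lies in $H^0$ or $H^1$. Index $\CK$ by the lifts of edges which cross the chosen tracks. Then every $Q_i$-equivariant operator that preserves all the $\CK_\Sigma$ lies in $\CB_i$.

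For positive $g\in\CB_i$ put $R_g=gR_ig^{-1}$. The ratio in the definition of the capacity equals
$$\det\bigl((1+R_g)^*(1+R_g)+z^2R_g^*R_g\bigr)^{1/2}.$$
Since $z^2\geq2$, the matrix in this expression is at least $\frac12(1+z^2R_g^*R_g)$. Therefore
$$\log\capa(1+R_i,zR_i)\geq\inf_{g}\ell(zR_g)-\tfrac12d|Q_i|\log2 ,$$
where $g$ runs over the positive invertible elements of $\CB_i$.

Combine this with Lemmas \ref{cap} and \ref{mix}, with \eqref{ltwo} and \eqref{finite}, and with the inequality $\frac52\log2+\log\frac87<2$. For $i$ large we find $\kappa$ and signed permutation matrices $u_\Sigma$ such that
$$\frac{\log|\det D(Y_i,V_u\otimes e^{-s\chi})|}{\kappa|Q_i|}\geq L_Y(D,e^{-s\chi})-d_-\log z-2d .$$
By Lemma \ref{lip} and \eqref{sizes}, the right hand side is at least
\begin{equation}\label{bound}
\nu\bigl(\log{\det}_GD-(3ns+2)\eta\bigr).
\end{equation}

\subsection{Removing the twists}
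The permutations underlying the $u_\Sigma$ define a cover $Y'\to Y_i$ of degree $\kappa$, possibly disconnected. Put $\nu'=\deg Y'=\kappa|Q_i|\nu$. Write $c=\sum_jc_j$ on $Y'$, with one cocycle $c_j$ for each component of the cut. Consider the Laurent polynomial
$$P(y,w)=\det D\Bigl(Y',\,y^\chi\prod_jw_j^{c_j}\Bigr).$$
The determinant we have just estimated is the value of $P$ at a point with $y=e^{-s}$ and all $w_j=\pm1$. The exponents of $y$ in $P$ lie in $[-n\eta\nu',n\eta\nu']$. The spans of the exponents of the $w_j$ add up to at most $\kappa|Q_i|d\leq\eta\nu'$.

Let $M(P)$ be the Mahler measure of $P$. Mahler's inequality bounds the sum of the absolute values of the coefficients of $P$ by $M(P)$ times $2$ raised to the sum of the spans. With \eqref{bound} this gives
$$\log M(P)\geq\nu'\bigl(\log{\det}_GD-(4ns+2n+3)\eta\bigr).$$

The cocycle $\theta$ is cohomologous to $\chi+kc$. So a further twist by $x^\theta$ replaces $(y,w)$ by $(xy,x^kw)$. It follows that $\log M(P)$ is the average over the unit torus of
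$$m(y,w)=\int_{|x|=1}\log|P(xy,x^kw)|\,dx .$$
Since $\theta>0$ on active edges, $P(xy,x^kw)$ is a polynomial in $x$ of bounded degree with constant term $1$. Hence $m(y,w)$ is continuous. Its average over the $r$-torsion points of the torus therefore tends to $\log M(P)$ as $r\to\infty$.

The sum of $m(y,w)$ over these points is $m(D,Y'')$, where $Y''$ is the abelian cover of $Y'$ defined by $\chi$ and the $c_j$ modulo $r$. Both $m(D,\cdot)$ and the degree are additive over components. So for $r$ large, some component $Y'''$ of $Y''$ satisfies
$$m(D,Y''')\geq\bigl(\log{\det}_GD-(4ns+2n+4)\eta\bigr)\deg Y''' .$$
The number $s$ was chosen before $\eta$, and $\eta$ is arbitrary. This proves the proposition. \qed

\section{Proof of Theorem \ref{thm3}}

There are countably many matrices and countably many finite index subgroups, so it suffices to prove the following. Given finitely many matrices over $\BZ G$, a finite index subgroup $G_0$ and $\epsilon>0$, there is a finite index subgroup $G'\leq G_0$ such that for each of the given matrices
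$$\Bigl|\frac{\log\det'D[G']}{[G:G']}-\log{\det}'_GD\Bigr|\leq\epsilon .$$
Restricting scalars, we may replace $G$ by any finite index subgroup of $G_0$. So we may assume that $G$ embeds in a right-angled Artin group. In particular it is RFRS and residually torsion free nilpotent. We use three facts about such groups.
\begin{enumerate}
\item The ring $\BQ G$ embeds in its Linnell division ring $\mathcal D$, and rank over $\mathcal D$ is von Neumann rank. Every matrix over $\BZ G$ has $\det'_G>0$. See \cite[Chapters 10 and 13]{Lu}.
\item The rank of a matrix after applying a homomorphism from $\BQ G$ to a field is at most its rank over $\mathcal D$ \cite{Jai}. The same holds for the subgroups of $G$.
\item Suppose that a square matrix is invertible over $\mathcal D$. Then, after restriction to a finite index subgroup, it is invertible over the rational Novikov ring of every character in some nonempty open set \cite[Theorem 5.2]{Kie}.
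\end{enumerate}

For each given nonzero $D$, choose a maximal square submatrix $D^\circ$ which is invertible over $\mathcal D$. Let $D'$ and $D''$ consist of the columns and the rows of $D$ which meet $D^\circ$. Then $D=D'(D^\circ)^{-1}D''$. The polar decompositions of $D'$ and $D''$ give
\begin{equation}\label{rank}
{\det}'D=\frac{\det(D'^*D')^{1/2}\,\det(D''D''^*)^{1/2}}{|\det D^\circ|}
\end{equation}
for Fuglede--Kadison determinants. Let $\Delta$ be the direct sum of all the square matrices which occur on the right, for all the given $D$. It is invertible over $\mathcal D$.

Apply (3) to $\Delta$, restrict scalars again, and choose a nonzero integral character $\theta$ in the open set. Truncating the inverse of $\Delta$ over the Novikov ring gives a matrix $E$ over $\BQ G$ with $E\Delta=1-A$, where $\theta$ is strictly positive on the support of $A$.

Choose a cover $X_0$ to which Lemma \ref{upper} applies for $E$ and for every summand of $\Delta$. Then choose $Y$ over $X_0$ by Proposition \ref{key}. Both $m(\cdot,Y)$ and $\log\det_G$ are additive under products and direct sums. So the lower bound for $1-A$ and the upper bounds for all the factors force a two-sided bound for each factor. We can thus make $m(S,Y)/\deg Y$ as close as we wish to $\log\det_GS$, for all summands $S$ of $\Delta$ at once.

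In particular, $D^\circ(Y,x^\theta)$ is invertible for all but finitely many $x$. By (2), applied to $\pi_1Y$, the matrix $D(Y,x^\theta)$ then has the same rank as $D^\circ(Y,x^\theta)$. Hence \eqref{rank} also holds for $D(Y,x^\theta)$, for all but finitely many $x$ on the unit circle.

Let $\theta_0$ be a cocycle representing the primitive class on $Y$ of which $\theta$ is a positive multiple. Replacing $\theta$ by $\theta_0$ does not change the numbers $m(S,Y)$. Let $Y_r$ be the connected $r$-fold cyclic cover of $Y$ defined by $\theta_0$. Then
$$\log{\det}'D(Y_r,1)=\sum_{x^r=1}\log{\det}'D(Y,x^{\theta_0}).$$
For a nonzero integral Laurent polynomial $p$, the average of $\log|p|$ over the $r$-th roots of unity which are not zeros of $p$ tends to $\log M(p)$ \cite[Lemma 13.53]{Lu}. Apply this to the three determinants in \eqref{rank}. We find that
$$\frac1r\log{\det}'D(Y_r,1)\longrightarrow\tfrac12m(D'^*D',Y)+\tfrac12m(D''D''^*,Y)-m(D^\circ,Y).$$
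After division by $\deg Y$, the limit is as close as we wish to $\log\det'_GD$. So we may take $G'=\pi_1Y_r$ with $r$ large. \qed

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{lemma}\label{adm}
If $\varphi$ is fully irreducible and atoroidal, then $G_\varphi$ is admissible.
\end{lemma}

\begin{proof}
The group $G_\varphi$ is hyperbolic \cite{Bri}, and it is virtually compact special by \cite{HaW} and \cite{Agol}. Let $P$ be a quasiconvex subgroup of infinite index. It is enough to show that every finitely generated subgroup of $P$ is quasiconvex in $P$. This is clear if $P\leq F$. Otherwise $P$ is a finitely generated mapping torus of the free group $P\cap F$, whose rank may be infinite.

Linton \cite{Lin} proves that a finitely generated mapping torus of a free group is locally quasiconvex if it contains no mapping torus of a nontrivial finitely generated free group. Mutanguha \cite{Mut} proves that, for irreducible atoroidal $\varphi$, every subgroup of $G_\varphi$ of the latter kind has finite index. So $P$ contains none, and it is locally quasiconvex.
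\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Write $G=G_\varphi=\langle F,t\mid txt^{-1}=\varphi(x)\rangle$. Define $\theta$ by $\theta(F)=0$ and $\theta(t)=-1$. Let $\partial\varphi\in M_n(\BZ F)$ be the Fox Jacobian of $\varphi$, and put $D=1-t^{-1}\partial\varphi$. Then $-\rho^{(2)}(G)=\log\det_GD$; see \cite[Section 7.4]{Lu} or \cite{Clay}. The matrix $D$ has the form required by Proposition \ref{key}.

Suppose that $\pi_1Y=\langle K,t^r\rangle$, where $\varphi^r(K)=K$. Let $\mathcal R_K$ be the cover of the rose corresponding to $K$. The polynomial $\det D(Y,x^\theta)$ is the reversed characteristic polynomial, in the variable $x^r$, of the lift of $\varphi^r$ acting on the $1$-chains of $\mathcal R_K$. This lift permutes the vertices. So its eigenvalues on $1$-chains are those of $\rho_K(\varphi^r)$ together with roots of unity. Jensen's formula gives
\begin{equation}\label{jensen}
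m(D,Y)/\deg Y=h(\varphi,K).
\end{equation}
Now let $Y$ be any connected finite cover, and put $K=F\cap\pi_1Y$. If $t^r\in\pi_1Y$, then $\langle K,t^r\rangle$ defines a cyclic cover of $Y$ dual to $\theta$. Passing to such a cover does not change $m(D,Y)/\deg Y$. Hence \eqref{jensen} holds for every $Y$.

Given $\epsilon>0$, take $X_0$ from Lemma \ref{upper}. Every finite index subgroup $K$ of $F\cap\pi_1X_0$ arises from a cover of $X_0$, by taking $r$ sufficiently divisible. So $h(\varphi,K)\leq-\rho^{(2)}(G)+\epsilon$ for all such $K$.

Conversely, let $K_0\leq F$ have finite index. Apply Proposition \ref{key} to a cover with group $\langle K_0,t^r\rangle$. By \eqref{jensen}, it produces $K\leq K_0$ with $h(\varphi,K)\geq-\rho^{(2)}(G)-\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Enumerate the finite index subgroups of $G$ as $N_1,N_2,\dots$, and put $G_0=G$. Suppose that $G_{i-1}$ has been chosen. By Theorem \ref{thm1} there is a finite index subgroup $K$ of $F\cap G_{i-1}\cap N_i$ with $|h(\varphi,K)+\rho^{(2)}(G)|<1/i$. Choose $r$ such that $\varphi^r(K)=K$ and $t^r\in G_{i-1}\cap N_i$. For $j\geq1$,
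$$H_1(\langle K,t^{rj}\rangle,\BZ)\cong\BZ\oplus\coker\bigl(\rho_K(\varphi^r)^j-1\bigr).$$
The logarithm of the order of the torsion subgroup, divided by $j$, tends to the logarithmic Mahler measure of the characteristic polynomial of $\rho_K(\varphi^r)$ \cite{SW}. This measure is $r[F:K]\,h(\varphi,K)$, and the subgroup $\langle K,t^{rj}\rangle$ has index $rj[F:K]$. So for $j$ large, $G_i=\langle K,t^{rj}\rangle$ satisfies
$$\Bigl|\frac{\log|\Tor H_1(G_i,\BZ)|}{[G:G_i]}+\rho^{(2)}(G)\Bigr|<\frac2i .$$
Since $G_i\leq G_{i-1}\cap N_i$, the resulting chain is cofinal.
\end{proof}

\end{document}
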